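\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\gf}{\mathrm{GF}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wdeg}{\operatorname{wdeg}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\begin{document}

\title{Decoding BCH Codes and LCD BCH Codes\\ Far Beyond Their Designed Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known polynomial-time decoders of a BCH code with small relative designed distance $\theta$ correct an error fraction of about $\theta/2$. We show that, for random errors, the designed distance is no barrier. For every fixed $q$ and all fixed $\theta,\ep>0$, every long $q$-ary BCH code with designed distance $\theta n$ can be decoded in deterministic polynomial time from a fraction $1-1/q-\ep$ of random errors. In particular, there are binary primitive BCH codes and LCD BCH codes of dimension $n^{1-o(1)}$ that can be decoded in polynomial time from a fraction $1/2-o(1)$ of random errors. At rate $1/\mathrm{polylog}\,n$ the same decoder runs in subexponential time. The decoder uses only linear algebra and polynomial root finding.
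\end{abstract}

\section{Introduction}

Let $\gf(q)$ denote the field with $q$ elements. A linear code $\C\subseteq\gf(q)^n$ is an \emph{LCD code} if it meets its dual only in the zero word \cite{Massey92}. Among cyclic codes, the LCD codes are exactly the reversible ones \cite{YM}. They were proposed for data storage \cite{Massey64}, and later as a defence against side-channel and fault attacks \cite{CG}.

Li, Li, Ding and Liu \cite{LLDL} studied two families of LCD BCH codes. They found the dimensions for many designed distances up to about $\sqrt n$, estimated them for some larger ones, and proved in several cases that the minimum distance equals the designed distance. The comparison of these two distances is a central theme in the theory of BCH codes; see \cite{ZYYZX} for recent progress. Behind it lies the question of how many errors such a code can correct. The minimum distance answers this question for the worst error pattern. For typical noise the answer can be much larger. For instance, extended primitive narrow-sense binary BCH codes achieve capacity on the erasure channel \cite{KKMPSU}. An erasure pattern can be decoded by solving linear equations, but no comparable general method exists for errors.

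The classical decoders \cite{Peterson,GZ,Berlekamp,Massey69} correct fewer than $\delta/2$ errors, where $\delta$ is the designed distance. List decoding \cite{Sudan,GS,KV,Wu} reaches the Johnson radius, which is $(\theta/2+O(\theta^2))n$ for $\delta=\theta n$. Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} recently list decoded Reed--Solomon codes up to capacity in large characteristic; see also \cite{Jeronimo,HKS}. Their theorem does not cover the Reed--Solomon codes that contain long BCH codes over a fixed field, and it fails in characteristic two \cite{Zhu}. In any case, decoding the Reed--Solomon supercode cannot take us past $\delta$ errors. Random errors beyond the Johnson radius have been corrected for interleaved Reed--Solomon codes \cite{BKY,CS,BCDZ}, whose symbols are long vectors.

Two results on related binary codes are useful for comparison. Saptharishi, Shpilka and Volk \cite{SSV} correct a fraction $1/2-o(1)$ of random errors in Reed--Muller codes of length $n=2^m$ and order $o(\sqrt m)$; these have dimension $n^{o(1)}$. Kopparty \cite{Kopparty} corrects a constant fraction of arbitrary errors in dual BCH codes of dimension up to about $\sqrt n$.

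The objective of this paper is to decode BCH codes efficiently at noise levels that are unrelated to their designed distance. Theorem~\ref{thm-main} treats BCH codes of any length and any offset. For fixed $\theta>0$ it corrects, in polynomial time, any fixed fraction of random errors below $1-1/q$, the point at which the channel transmits no information. Since a primitive BCH code with designed distance $\theta n$ has dimension $n^{1-O(\theta)}$, the theorem applies to codes of nearly linear dimension. To our knowledge, no earlier polynomial-time algorithm decoded these codes from a number of errors exceeding their designed distance by an arbitrarily large factor.

The proof has three steps. First, the spectrum of the code is covered by a few short intervals. This refines the description by forbidden digit patterns that Mann \cite{Mann} and Berlekamp \cite{Berlekamp} used to compute dimensions, and that was adapted to LCD codes in \cite{LLDL}. It represents a codeword by a few polynomials of small degree. Second, we interpolate with these polynomials as unknowns. Several unknowns also appear in \cite{PV,BCPZZ}, and multiplicities at all alphabet symbols are due to Koetter and Vardy \cite{KV}. Our count, however, is made modulo the relations that hold on the code, in the spirit of the Hilbert function arguments of Smolensky \cite{Smolensky}. Each interpolation condition then costs only about $1/q$ in degree. Third, we use the randomness of the errors to show that the transmitted word is an eigenvalue of a matrix pencil built from the interpolants.

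\section{BCH codes and some tools}

This section fixes the notation and recalls two standard lemmas. Throughout, $q$ is fixed, and implied constants may depend on $q$.

\subsection{BCH codes and their spectra}

Let $\gcd(n,q)=1$, let $m$ be the order of $q$ modulo $n$, and put $\F=\gf(q^m)$. Let $\beta\in\F$ have order $n$, and write $x_i=\beta^i$. For $2\le\delta\le n$ and an integer $b$, the BCH code
$$
\C=\C_{(q,n,\delta,b)}=\Big\{c\in\gf(q)^n:\ \sum_{i=0}^{n-1}c_i\beta^{ij}=0\ \text{ for } b\le j\le b+\delta-2\Big\}
$$
has \emph{designed distance} $\delta$. It is \emph{primitive} if $n=q^m-1$. We always assume that $\C\neq\{0\}$, and we put $\theta=\delta/n$. Algorithms are given $\F$ and $\beta$ as part of the description of the code.

For $c\in\C$ and a residue $a$ modulo $n$, set $A_a(c)=n^{-1}\sum_i c_i\beta^{-ai}$. Then $c_i=\sum_a A_a(c)x_i^a$ and $A_{qa}(c)=A_a(c)^q$. Moreover, $A_a(c)=0$ for $a$ in the set
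$$
I=\{-b-\delta+2,\ldots,-b\}\bmod n.
$$
Hence $A_a(c)$ can be nonzero only if $a$ lies in the \emph{spectrum}
$$
\mathcal A=\{0\le a<n:\ q^ja\bmod n\notin I\ \text{ for all } j\ge0\}.
$$
As is well known, $\dim\C=|\mathcal A|$. With
\begin{equation}\label{eq-f}
f_c(X)=\sum_{l=0}^{n-\delta}A_{l+1-b}(c)X^l,\qquad\text{we have}\qquad c_i=x_i^{1-b}f_c(x_i).
\end{equation}
In particular, a nonzero codeword has weight at least $\delta$.

\subsection{The channel}

The \emph{$q$-ary symmetric channel} with error probability $p$ turns $c$ into $y=c+\nu$. The coordinates of $\nu$ are independent. Each is $0$ with probability $1-p$, and is each given nonzero symbol with probability $p/(q-1)$. Writing $\lambda=1-pq/(q-1)$, we have
\begin{equation}\label{eq-channel}
\Pr[\nu_i=0]=\frac{1-\lambda}{q}+\lambda,\qquad \Pr[\nu_i=a]=\frac{1-\lambda}{q}\quad(a\ne0).
\end{equation}
We call $\lambda$ the \emph{bias}. If $p\le1-1/q-\ep$, then $\lambda\ge\ep$.

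\subsection{Two standard lemmas}

\begin{lemma}\label{lem-poly}
Let $V$ be a vector space over $\gf(q)$. Let $\phi:\gf(q)^k\to V$ be a nonzero function given by a polynomial of degree at most $D$ with coefficients in $V$. Then $\phi$ is nonzero at some point of Hamming weight at most $D$, and it is nonzero on at least a fraction $q^{-D}$ of all points.
\end{lemma}

\begin{proof}
Reduce the polynomial so that every variable has degree less than $q$, and choose a monomial of largest total degree. It involves at most $D$ variables. However the other variables are fixed, the coefficient of this monomial is unchanged, so the restricted function is nonzero. Both claims follow.
\end{proof}

\begin{lemma}[{\cite{McDiarmid}}]\label{lem-mcd}
Let $\tau$ be a real function of $k$ independent random variables that changes by at most $\sigma$ when one variable is changed. For $s\ge0$, each of the events $\tau\ge\E\tau+s$ and $\tau\le\E\tau-s$ has probability at most $\exp(-2s^2/(k\sigma^2))$.
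\end{lemma}

\section{The spectrum of a BCH code with large designed distance}

In this section we show that $\mathcal A$ can be covered by few intervals of small total length, although it may contain nearly $n$ elements on a logarithmic scale.

\begin{proposition}\label{prop-cover}
Let $0<\rho<1$, and let $s$ be the least integer with $q^s\ge3/\theta$. Put
$$
u=\lceil4\ln(4/\rho)\rceil,\qquad \ell=2q^su,\qquad K=\lceil n/q^\ell\rceil,
$$
and suppose that $q^\ell\le n$. Then one can compute in polynomial time an integer $r\le q^\ell$, integers $0\le a_1,\ldots,a_r\le n-\delta$, and $\gf(q)$-linear maps $c\mapsto g_{c,j}\in\F[X]$ such that
\begin{equation}\label{eq-split}
f_c=\sum_{j=1}^rX^{a_j}g_{c,j},\qquad \deg g_{c,j}<K,\qquad \dim\C\le rK\le\rho n.
\end{equation}
\end{proposition}

\begin{proof}
The open arc of $\mathbb R/\mathbb Z$ from $(-b-\delta+1)/n$ to $(-b+1)/n$ has length $\theta$, and the multiples of $1/n$ on it are the points $a/n$ with $a\in I$. Since $\theta\ge3q^{-s}$, the arc contains an interval $[\omega q^{-s},(\omega+1)q^{-s})$ with $0\le\omega<q^s$. Regard $\omega$ as a word of $s$ digits. For $a\in\mathcal A$, the base-$q$ expansion of $a/n$ does not contain $\omega$.

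Take a uniformly random word of length $2q^s$, and let $V$ count the occurrences of $\omega$ that start in one of the first $q^s$ positions. Then $\E V=1$. Two occurrences at distance $j\ge1$ prescribe $s+\min(j,s)$ digits, so
$$
\E V^2\le1+2\sum_{j=1}^{s-1}q^{-j}+1\le4.
$$
Thus $\Pr[V>0]\ge(\E V)^2/\E V^2\ge1/4$. Cutting a word of length $\ell$ into $u$ such pieces shows that at most $(3/4)^uq^\ell$ words of length $\ell$ avoid $\omega$.

The integers $a$ for which $a/n$ has prescribed first $\ell$ digits are consecutive, and there are at most $K$ of them. The map $a\mapsto(a+b-1)\bmod n$ sends such a set to at most two intervals. By \eqref{eq-f}, the exponents that can occur in $f_c$ are therefore covered by $r\le2(3/4)^uq^\ell\le q^\ell$ nonempty intervals in $[0,n-\delta]$, each with at most $K$ elements. Let $a_j$ be the least element of the $j$th interval. Assigning each exponent to one interval that contains it defines the $g_{c,j}$. Finally, $K\le2n/q^\ell$ gives $|\mathcal A|\le rK\le4(3/4)^un\le\rho n$.
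\end{proof}

The next estimate is not needed for decoding. It shows how large the codes under consideration are. Sharper results for narrow-sense codes go back to \cite{Mann,Berlekamp}.

\begin{proposition}\label{prop-dim}
If $n=q^m-1$ and $\theta\le q^{-8}$, then $\dim\C\ge q^m(1-4q\theta)^m-1$.
\end{proposition}

\begin{proof}
Let $s$ now be the largest integer with $q^{m-s}\ge\delta$. Then $q^{-s}<q\theta$ and $8\le s<m$. Write the residues modulo $n$ as words of $m$ digits, so that multiplication by $q$ is a cyclic shift. The elements of $I$ have at most two distinct prefixes of length $s$.

For a random word of length $m$, consider the $m$ events that a given cyclic shift begins with one of these prefixes. Each has probability at most $2q^{-s}$ and is independent of the collection of all but at most $2s-2$ of the others. With $\xi=4q^{-s}$ we have $(1-\xi)^{2s-2}\ge1-8sq^{-s}\ge1/2$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} shows that, with probability at least $(1-\xi)^m$, none of the events occurs. Each such word, except possibly the one representing $q^m-1$, gives an element of $\mathcal A$.
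\end{proof}

\section{Interpolation on the code}

From now on we fix $0<\ep\le1/2$ and put
\begin{equation}\label{eq-par}
M=\lceil1/\ep\rceil,\qquad J=M+q-1,\qquad \eta=\frac{\theta}{8J},\qquad \rho=\frac{\eta^4}{8q^3}.
\end{equation}
We assume that Proposition~\ref{prop-cover} applies with this $\rho$, and we keep its notation. Put $\Delta=\lfloor8q^2r/\eta^2\rfloor$. Then \eqref{eq-split} gives
\begin{equation}\label{eq-small}
K\le\eta n,\qquad \Delta K\le\eta n,\qquad \Delta\ln q\le\eta^2n,\qquad |\C|\le\exp(\eta^2n).
\end{equation}

Let $Y=(Y_1,\ldots,Y_r)$ be indeterminates, and write $g_c=(g_{c,1},\ldots,g_{c,r})$. For $P\in\F[X,Y]$ and $c\in\C$, define
$$
P[c]=P(X,g_c(X))\in\F[X].
$$
Let $\deg_YP$ be the total degree in $Y$. Let $\wdeg P$ be the weighted degree in which $X$ has weight $1$ and every $Y_j$ has weight $K$. Then $\deg P[c]\le\wdeg P$. The linear form
$$
L=\sum_{j=1}^rX^{a_j}Y_j
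$$
satisfies $L[c]=f_c$ and $\wdeg L\le n-\delta+K$. For $c\in\C$, the \emph{translate} $P^c=P(X,Y+g_c(X))$ satisfies $P^c[c']=P[c'+c]$. Translation increases neither $\deg_Y$ nor $\wdeg$.

For $t\ge0$, let $h(t)$ be the rank over $\F(X)$ of the matrix
$$
\big(Y^\alpha[c]\big)_{|\alpha|\le t,\ c\in\C},
$$
whose rows are indexed by the monomials of degree at most $t$. Clearly $h(0)=1$ and $h(t)\le\binom{t+r}{r}$. For a position $i$ and $a\in\gf(q)$, let $\C_{i,a}=\{c\in\C:c_i=a\}$. Let $h_{i,a}(t)$ be the rank over $\F$ of the matrix obtained by keeping only the columns in $\C_{i,a}$ and setting $X=x_i$.

The following lemma is where we use the fact that the symbols lie in the small field.

\begin{lemma}\label{lem-share}
For all $i$, $a$ and $t$, we have $h_{i,a}(t)\le h(t+q-1)/q$.
\end{lemma}

\begin{proof}
The number $h_{i,a}(t)$ is the dimension of the space of functions $c\mapsto R(g_c(x_i))$ on $\C_{i,a}$, where $R\in\F[Y]$ has degree at most $t$. Since $\C$ is a nonzero cyclic code, the sets $\C_{i,a}$ are nonempty and are translates of one another. The map $c\mapsto g_c(x_i)$ is additive, and translation preserves the degree of $R$. So $h_{i,a}(t)$ does not depend on $a$.

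By \eqref{eq-f}, the polynomial $1-\big(x_i^{1-b}L(x_i,Y)-a\big)^{q-1}$, evaluated at $g_c(x_i)$, is the indicator function of $\C_{i,a}$. Multiplying by these indicators, we see that the functions $c\mapsto R(g_c(x_i))$ on $\C$ with $\deg R\le t+q-1$ form a space of dimension at least $\sum_ah_{i,a}(t)$. That dimension is at most $h(t+q-1)$, because setting $X=x_i$ cannot increase the rank of a polynomial matrix.
\end{proof}

\begin{lemma}\label{lem-slow}
There is an integer $0\le t\le\Delta$ with $h(t+q-1)\le(1+\eta)h(t)$.
\end{lemma}

\begin{proof}
Let $\mu=\lceil6q/\eta^2\rceil+1\le8q/\eta^2$, so that $(q-1)r\mu\le\Delta$. Suppose that the inequality fails for $t=j(q-1)$ with every $0\le j<r\mu$. Then
$$
(1+\eta)^{r\mu}<h\big((q-1)r\mu\big)\le\binom{(q-1)r\mu+r}{r}\le(3q\mu)^r.
$$
This is impossible, since $(1+\eta)^\mu\ge\binom{\mu}{2}\eta^2\ge3q\mu$.
\end{proof}

We say that $P$ \emph{annihilates} a word $w\in\gf(q)^n$ if $P[c](x_i)=0$ for every $i$ and every $c\in\C$ with $c_i=w_i$.

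\begin{proposition}\label{prop-interp}
Every $w\in\gf(q)^n$ is annihilated by a polynomial $P$ with $\deg_YP\le\Delta$ and $\wdeg P\le n/q+2\eta n$ such that $P[c]\ne0$ for some $c\in\C$.
\end{proposition}

\begin{proof}
Take $t$ as in Lemma~\ref{lem-slow}. Choose $h(t)$ monomials $Y^\alpha$ of degree at most $t$ whose rows are independent over $\F(X)$. We look for $P=\sum_\alpha p_\alpha(X)Y^\alpha$, supported on these monomials, with $\deg p_\alpha\le(1+\eta)n/q$. There are more than $h(t)(1+\eta)n/q$ unknown coefficients.

The requirement at position $i$ is a homogeneous linear system of rank at most $h_{i,w_i}(t)$. By Lemmas~\ref{lem-share} and \ref{lem-slow}, this rank is at most $(1+\eta)h(t)/q$. Hence there is a nonzero solution. By the choice of the monomials, $P[c]\ne0$ for some $c$. Finally, $\wdeg P\le(1+\eta)n/q+\Delta K\le n/q+2\eta n$ by \eqref{eq-small}.
\end{proof}

We need a polynomial that is nonzero at a prescribed codeword. Let $\tau(w)$ be the least weighted degree of a polynomial $P$ that annihilates $w$ and satisfies $\deg_YP\le\Delta$ and $P[0]\ne0$. Such polynomials exist, for example $X^n-1$.

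\begin{proposition}\label{prop-typical}
If $w$ is uniformly distributed on $\gf(q)^n$, then
$$
\Pr\big[\tau(w)>n/q+4\eta n\big]\le\exp(-2\eta^2n).
$$
\end{proposition}

\begin{proof}
Put $\tau_0=n/q+2\eta n$. Fix $w$, and take $P$ from Proposition~\ref{prop-interp}. The map $c\mapsto P[c]$ is a nonzero polynomial function of degree at most $\Delta$ on the $\gf(q)$-space $\C$. By Lemma~\ref{lem-poly}, $P[c]\ne0$ for at least a fraction $q^{-\Delta}$ of the codewords. For each such $c$, the translate $P^c$ annihilates $w-c$ and has $P^c[0]\ne0$, so $\tau(w-c)\le\tau_0$. This holds in every coset of $\C$. Therefore
\begin{equation}\label{eq-rare}
\Pr[\tau(w)\le\tau_0]\ge q^{-\Delta}.
\end{equation}

We now enlarge this event by concentration of measure, as in the blowing-up lemma \cite{AGK}. If $w'$ differs from $w$ only at position $i$ and $P$ annihilates $w$, then $(X-x_i)P$ annihilates $w'$. Thus changing one coordinate changes $\tau$ by at most $1$. Lemma~\ref{lem-mcd}, together with \eqref{eq-rare} and \eqref{eq-small}, yields
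$$
\E\tau\le\tau_0+\sqrt{\tfrac12\Delta n\ln q}\le\tau_0+\eta n.
$$
A second application of Lemma~\ref{lem-mcd}, with $s=\eta n$, completes the proof.
\end{proof}

\section{Decoding BCH codes from random errors}

\subsection{The decoder}

Put $D=J\Delta+1$. For a word $y$ and an integer $N$, let $\Lambda(y,N)$ be the $\F$-space of all $Q\in\F[X,Y]$ with $\deg_YQ\le D$ and $\wdeg Q<N$ such that, for all $i$ and all $c\in\C$,
\begin{equation}\label{eq-mult}
(X-x_i)\mid Q[c],\qquad\text{and}\qquad (X-x_i)^{M+1}\mid Q[c]\ \text{ if } c_i=y_i.
\end{equation}
On receiving $y$, the decoder carries out the following steps for each $N=1,\ldots,(M+1)n$.
\begin{enumerate}
\item Compute a basis $Q_1,\ldots,Q_v$ of $\Lambda(y,N)$.
\item Form the matrix $B(Z)$ over $\F[X,Z]$ whose rows list the coefficients, with respect to the monomials in $Y$ of degree at most $D$, of
$$
Q_1,\ldots,Q_v\qquad\text{and}\qquad (L-Z)Y^\alpha\quad(|\alpha|\le D-1).
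$$
\item Compute a nonzero minor $H(X,Z)$ of $B(Z)$ of the largest possible order.
\item Find all $f\in\F[X]$ with $\deg f\le n-\delta$ and $H(X,f)=0$. For each of them, record the word $(x_i^{1-b}f(x_i))_i$ if it lies in $\C$.
\end{enumerate}
The output is a recorded codeword nearest to $y$.

\begin{lemma}\label{lem-time}
The decoder can be implemented deterministically in time $n^{O(1)}(qmrM)^{O(D)}$, where both constants in the exponents are absolute.
\end{lemma}

\begin{proof}
There are at most $(r+1)^D$ monomials in $Y$ of degree at most $D$. So Step 1 has at most $N(r+1)^D$ unknowns.

The conditions \eqref{eq-mult} at position $i$ depend on $c$ only through $g_c$ modulo $(X-x_i)^{M+1}$. The images of $\C$ and of $\C_{i,y_i}$ under this reduction are affine spaces over $\gf(q)$ of dimension at most $k=mr(M+1)$. They can be parametrized by Gaussian elimination. Each condition says that a polynomial function of degree at most $D$ vanishes on one of these spaces. By Lemma~\ref{lem-poly}, it is enough to impose it at the parameter vectors of weight at most $D$, of which there are at most $(qk+1)^D$. This gives an explicit linear system for $\Lambda(y,N)$.

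The entries of $B(Z)$ have degree at most $(M+1)n$ in $X$ and at most $1$ in $Z$. Step 3 is therefore polynomial in $n$, $M$ and the size of the matrix, by fraction-free elimination \cite{Bareiss}. Step 4 is the root-finding step of list decoding. It takes deterministic polynomial time by the algorithm of Roth and Ruckenstein \cite{RR}, combined with Berlekamp's factoring algorithm \cite{Berlekamp}.
\end{proof}

\subsection{When a codeword is recorded}

The following criterion does not require us to know the other solutions of the equations $Q_1=\cdots=Q_v=0$.

\begin{lemma}\label{lem-pencil}
Let $c\in\C$ agree with $y$ in exactly $z$ positions, and put $N=n+Mz$. Suppose that $(L-f_c)\Gamma\in\Lambda(y,N)$ for some $\Gamma\in\F[X,Y]$ with $\deg_Y\Gamma\le D-1$ and $\Gamma[c]\ne0$. Then the decoder records $c$.
\end{lemma}

\begin{proof}
For $Q\in\Lambda(y,N)$, the polynomial $Q[c]$ has degree less than $N$. By \eqref{eq-mult} it has at least $N$ zeros, counted with multiplicity. Hence $Q[c]=0$.

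Let $\varrho$ be the rank of $B(Z)$ over $\F(X,Z)$. We claim that $B(f_c)$ has rank less than $\varrho$. This gives $H(X,f_c)=0$ and proves the lemma.

Suppose that the claim is false. Let $\mathcal O$ be the localization of $\F(X)[Z]$ at the prime $Z-f_c$. Some minor of $B(Z)$ of order $\varrho$ is then a unit of $\mathcal O$. Invertible row and column operations over $\mathcal O$ bring $B(Z)$ to a matrix with an identity block of order $\varrho$ and zeros elsewhere. Consequently, every linear relation among the rows of $B(f_c)$ is the value at $Z=f_c$ of a relation among the rows of $B(Z)$ with coefficients in $\mathcal O$.

By hypothesis, there is a relation $\sum_l\gamma_lQ_l=(L-f_c)\Gamma$ with $\gamma_l\in\F$. It lifts to
$$
\sum_l\tilde\gamma_l\,Q_l=(L-Z)\,\tilde\Gamma,\qquad \tilde\gamma_l\in\mathcal O,\quad \tilde\Gamma\in\mathcal O[Y],\quad \tilde\Gamma|_{Z=f_c}=\Gamma.
$$
Substitute $Y=g_c$. The left side vanishes, so $(f_c-Z)\tilde\Gamma(g_c)=0$ in the domain $\mathcal O$. Thus $\tilde\Gamma(g_c)=0$, and setting $Z=f_c$ gives $\Gamma[c]=0$. This is a contradiction.
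\end{proof}

\subsection{Random errors satisfy the criterion}

Let $z(\nu)$ denote the number of zero coordinates of $\nu$. The polynomial constructed next is used only in the analysis.

\begin{proposition}\label{prop-gamma}
Let $\nu$ be the noise of a $q$-ary symmetric channel with bias $\lambda\ge1/M$. With probability at least $1-(J+1)\exp(-2\eta^2n)$, there is a polynomial $\Gamma$ with $\deg_Y\Gamma\le D-1$ and $\Gamma[0]\ne0$ such that
$$
L\Gamma\in\Lambda\big(\nu,\;n+Mz(\nu)\big).
$$
\end{proposition}

\begin{proof}
\emph{Case 1:} $\lambda=1/M$. For each position $i$, make a list consisting of $M$ copies of $\nu_i$ and one copy of each nonzero element of $\gf(q)$. The list has $J$ entries. Put it in uniformly random order, independently for each $i$, and call its $j$th entry $w^{(j)}_i$. By \eqref{eq-channel}, we have $\Pr[\nu_i=0]=J/(qM)$, and hence
$$
\Pr[w^{(j)}_i=0]=\frac MJ\cdot\frac{J}{qM}=\frac1q,\qquad
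\Pr[w^{(j)}_i=a]=\frac1J\Big(\frac{M-1}{q}+1\Big)=\frac1q\quad(a\ne0).
$$
So each of the words $w^{(1)},\ldots,w^{(J)}$ is uniformly distributed on $\gf(q)^n$. They are not independent of one another, and we do not need them to be.

By Proposition~\ref{prop-typical} and Lemma~\ref{lem-mcd}, except with probability at most $(J+1)\exp(-2\eta^2n)$,
\begin{equation}\label{eq-good}
\tau(w^{(j)})\le\frac nq+4\eta n\quad(1\le j\le J),\qquad z(\nu)\ge\frac{Jn}{qM}-\eta n.
\end{equation}
Assume \eqref{eq-good}. Let $P_j$ attain the minimum in the definition of $\tau(w^{(j)})$, and put $\Gamma=P_1\cdots P_J$. Then $\deg_Y\Gamma\le J\Delta=D-1$ and $\Gamma[0]\ne0$.

We check the conditions \eqref{eq-mult} for $Q=L\Gamma$ and $y=\nu$. Let $c\in\C$ and $a=c_i$. The factor $P_j[c]$ vanishes at $x_i$ whenever $w^{(j)}_i=a$, and $L[c]=f_c$ vanishes at $x_i$ if $a=0$. So the order of $Q[c]$ at $x_i$ is at least
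$$
M\cdot\mathbf 1_{a=\nu_i}+\mathbf 1_{a\ne0}+\mathbf 1_{a=0}=1+M\cdot\mathbf 1_{a=\nu_i},
$$
as required.

It remains to check the degree. By \eqref{eq-good},
$$
\wdeg Q\le n-\delta+K+\frac{Jn}{q}+4J\eta n,\qquad n+Mz(\nu)\ge n+\frac{Jn}{q}-M\eta n.
$$
Since $\delta=8J\eta n$, $K\le\eta n$ and $M\le J$, we get
$$
n+Mz(\nu)-\wdeg Q\ge(3J-1)\eta n>0.
$$

\emph{Case 2:} $\lambda>1/M$. Draw $\nu^*$ with bias $1/M$. Obtain $\nu$ from it by setting each coordinate to zero, independently, with probability $1-(1-\lambda)/(1-1/M)$. Then $\nu$ has bias $\lambda$. Take the polynomial $\Gamma$ given by Case 1 for $\nu^*$, and multiply it by $(X-x_i)^M$ for each $i$ with $\nu_i\ne\nu_i^*$. The conditions \eqref{eq-mult} now hold for $\nu$. Each such position adds $M$ both to the weighted degree and to $n+Mz$, so the degree condition is preserved.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm-main}
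For each prime power $q$ there is a constant $\kappa$ with the following property. Let $\C=\C_{(q,n,\delta,b)}$ be a nonzero BCH code, let $m$ be the order of $q$ modulo $n$, and let $\theta=\delta/n$. Let $0<\ep\le1/2$, and suppose that
$$
T:=(\theta\ep)^{-\kappa/\theta}\le n.
$$
Then there is a deterministic decoder for $\C$ with running time $n^{O(1)}(2m)^T$, where the exponent $O(1)$ is an absolute constant. For every codeword and every $q$-ary symmetric channel with error probability $p\le1-1/q-\ep$, it returns the transmitted codeword except with probability at most
$$
\frac{2q}{\ep}\exp\Big(-\frac{\theta^2\ep^2}{32q^2}\,n\Big).
$$
In particular, for fixed $\theta$ and $\ep$ the running time is polynomial in $n$.
\end{theorem}

\begin{proof}
Use the parameters \eqref{eq-par}. We have $J\le q/\ep$ and $\eta\ge\theta\ep/(8q)$. In Proposition~\ref{prop-cover} we have $q^s<3q/\theta$ and $u=O(\log(1/\theta\ep))$. Hence $q^\ell$, $r$ and $D$ are all at most $(\theta\ep)^{-O(1/\theta)}$. If $\kappa$ is large enough, then $q^\ell\le T\le n$, so that proposition applies. For large $\kappa$, Lemma~\ref{lem-time} also gives the stated running time.

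Let $y=c+\nu$. The bias is $\lambda\ge\ep\ge1/M$. Suppose that $\Gamma$ is as in Proposition~\ref{prop-gamma}. Translating $L\Gamma$ by $-c$ gives
$$
(L-f_c)\,\Gamma^{-c}\in\Lambda\big(y,\;n+Mz(\nu)\big),\qquad \Gamma^{-c}[c]=\Gamma[0]\ne0.
$$
Since $c$ agrees with $y$ in $z(\nu)$ positions, Lemma~\ref{lem-pencil} shows that $c$ is recorded.

We finally show that $c$ is very likely the unique codeword nearest to $y$. For a nonzero $c'\in\C$, the distance from $y$ to $c+c'$ exceeds the distance from $y$ to $c$ by
$$
\sum_{i:\,c'_i\ne0}\big(\mathbf 1_{\nu_i=0}-\mathbf 1_{\nu_i=c'_i}\big).
$$
This is a sum of at least $\delta$ independent terms in $[-1,1]$, each with mean $\lambda$. By Lemma~\ref{lem-mcd}, it is nonpositive with probability at most $\exp(-\delta/(2M^2))$. As $\delta=8J\eta n$ and $\eta\le1/(8M)$, this is at most $\exp(-32\eta^2n)$. By \eqref{eq-small}, the union over all $c'$ has probability at most $\exp(-31\eta^2n)$.

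The total failure probability is therefore at most $(J+2)\exp(-2\eta^2n)$, which is within the stated bound.
\end{proof}

\begin{remark}
The decoder also serves every subcode of $\C$, and hence every cyclic code whose BCH bound is at least $\theta n$. For $q=2$ it serves every fixed binary-input memoryless channel of positive capacity. Indeed, randomized processing of the output turns such a channel into a binary symmetric channel with $p<1/2$.
\end{remark}

\section{Primitive BCH codes and the two families of LCD BCH codes}

In this section $n=q^m-1$. The first family of LCD codes in \cite{LLDL} consists of the codes
$$
\C_{(q,n,2t,\frac n2-t+1)}\quad(q\text{ odd}),\qquad \C_{(q,n,2t-1,\frac{n+1}2-t+1)}\quad(q\text{ even}).
$$
The second consists of the codes $\C_{(q,n,2t,n-t+1)}$. Theorem~\ref{thm-main} and Proposition~\ref{prop-dim} allow any offset, so they apply to both families and to the narrow-sense codes.

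\begin{corollary}\label{cor-main}
Let $\C$ run through a sequence of nonzero primitive BCH codes over $\gf(q)$, for example LCD BCH codes from either family, with $n\to\infty$ and designed distance $\theta n$. In each case below, $\C$ can be decoded on the $q$-ary symmetric channel with $p\le1-1/q-\ep$, with failure probability $\exp(-n^{1-o(1)})$.
\begin{enumerate}
\item If $\ep$ is fixed and $\theta$ tends to a positive constant, the time is $n^{O(1)}$ with an absolute exponent. For small $\theta$ the dimension is at least $n^{1-O(\theta)}$.
\item If $\ep=\theta\sim5\kappa\,\dfrac{\ln\ln\ln n}{\ln\ln n}$, the time is $n^{O(1)}$ and the dimension is $n^{1-o(1)}$.
\item If $0<\gamma<1$ is fixed and $\ep=\theta\sim\dfrac{3\kappa}{\gamma}\cdot\dfrac{\ln\ln n}{\ln n}$, the time is at most $2^{n^\gamma}$ for large $n$, and the rate is at least $(\ln n)^{-O(1/\gamma)}$.
\end{enumerate}
\end{corollary}

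\begin{proof}
Here $m=O(\log n)$. In the three cases, $T$ is bounded, at most $(\ln n)^{2/5+o(1)}$, and at most $n^{2\gamma/3+o(1)}$, respectively. So $T\le n$ for large $n$. Moreover, $(2m)^T$ is $n^{o(1)}$ in the first two cases and $2^{o(n^\gamma)}$ in the third. The claims on time and failure probability follow from Theorem~\ref{thm-main}. The claims on dimension and rate follow from Proposition~\ref{prop-dim}, since $(1-4q\theta)^m=n^{-O(\theta)}$.
\end{proof}

\begin{example}
Let $q=2$, $8\mid m$ and $t=n/255$, and consider the LCD BCH code $\C_{(2,n,2t,n-t+1)}$. Its spectrum consists of the $m$-bit words without eight cyclically consecutive equal bits. The number of these grows like $\zeta^m$, where $\zeta=1.99196\ldots$ is the largest root of $\zeta^7=\zeta^6+\cdots+\zeta+1$. So the dimension exceeds $n^{0.99}$ for large $m$.

Since $t\mid n$, the minimum distance is exactly $2t<0.008\,n$ by \cite{LLDL}. The Johnson radius is below $0.004\,n$. By Theorem~\ref{thm-main}, this code can be decoded in polynomial time on the binary symmetric channel with $p=0.49$, with a failure probability that is exponentially small in $n$.
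\end{example}

\section{Concluding remarks}

This paper establishes the following results.
\begin{enumerate}
\item Every long BCH code whose designed distance is a fixed fraction of its length can be decoded in polynomial time from any fixed fraction of random errors below $1-1/q$.
\item The primitive narrow-sense BCH codes and both families of LCD BCH codes in \cite{LLDL} contain codes of dimension $n^{1-o(1)}$ that can be decoded in polynomial time from a fraction $1-1/q-o(1)$ of random errors.
\item At rate $1/\mathrm{polylog}\,n$, the same noise level can be handled in time $2^{n^\gamma}$, for any fixed $\gamma>0$.
\end{enumerate}

The results have two limitations. First, the constants are very large, and the decoder is not meant for practical lengths. Second, the rate of the codes tends to zero. In Proposition~\ref{prop-gamma}, the interpolation losses must be paid for by the saving of $\delta$ in the degree of $L$. This forces the rate to be smaller than a power of $\theta$, whereas a primitive BCH code of positive rate has $\theta=O(1/\log n)$. We have not found an efficient decoder for BCH codes of positive rate at a constant noise level, and we leave this as an open problem.

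\end{document}
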